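\documentclass{amsart}

\usepackage{a4wide}
\usepackage{amssymb}
\usepackage[utf8]{inputenc}

\renewcommand{\phi}{\varphi}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\S}{{\mathbb{S}}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\C}{{\mathbb{C}}}
\newcommand{\R}{{\mathbb{R}}}
\newcommand{\Q}{{\mathbb{Q}}}
\newcommand{\Z}{{\mathbb{Z}}}
\newcommand{\CP}{{\mathbb{CP}}}
\newcommand{\LL}{{\mathcal{L}}}
\newcommand{\OO}{{\mathcal{O}}}
\newcommand{\st}{{\mathrm{st}}}
\newcommand{\abs}[1]{{\left\lvert #1\right\rvert}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}{Lemma}

\theoremstyle{definition}
\newtheorem*{defi}{Definition}

\numberwithin{equation}{section}

\begin{document}

\title[Exact desingularisation of quotient singularities]{Exact
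  desingularisation of quotient singularities in dimension six}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
  We show that the standard contact lens space $\S^5/\Z_k$ has a
  Liouville filling for every $k\ge 4$.  This disproves the conjecture
  that links of isolated quotient singularities of complex dimension
  at least three are never exactly fillable, which would have been a
  symplectic counterpart of Schlessinger's rigidity theorem.  As a
  corollary, the corresponding orbifold points can be resolved without
  changing the symplectic class or the volume.

  More generally, we prove that over any closed integral symplectic
  $4$--manifold, every Boothby--Wang bundle of sufficiently high level
  is filled by a Liouville form on its disc bundle.
\end{abstract}

\maketitle

\section{Introduction}

Let $\Gamma\subset U(n)$ be a non-trivial finite group that acts freely
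on the unit sphere.  The quotient $\C^n/\Gamma$ is the local model for
an isolated singularity of a symplectic orbifold, and its link
$\S^{2n-1}/\Gamma$ inherits a contact structure from the sphere.  To
get rid of the singular point, one replaces a neighbourhood of it by a
symplectic filling of the link.  This can always be done
\cite{CFM,NP1}, and Niederkrüger and Pasquotto \cite{NP2} have
desingularised torus quotients even when the singularities are not
isolated.  These constructions use blow-ups or symplectic cuts.  They
insert closed symplectic submanifolds, so the new form is not exact
near the former singularity.  The question is whether this can be
avoided, that is, whether the link has a Liouville filling.

For $n=2$ it does, because the minimal resolution can be deformed to a
Stein surface \cite{BdO}.  For $n\ge 3$ the known results point the
other way.  The singularity has no non-trivial complex deformations
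\cite{Schlessinger}, and there are topological obstructions to
Weinstein fillings \cite{EKP,PP}.  Eliashberg conjectured that
$\mathbb{RP}^{2n-1}$ has no Liouville filling either.  This was proved
by Ghiggini and Niederkrüger for odd $n$ \cite{GN}, and by Zhou, first
when $n$ is not a power of two \cite{Zhou1} and then for all $n\ge3$
\cite{Zhou2}.  Zhou also excluded Liouville fillings for many other
groups, among them all those for which $\C^3/\Gamma$ is terminal.  The
general conjecture is that no such link is Liouville fillable once
$n\ge 3$ (see \cite{Zhou2}).

We show that this conjecture is false.  Write $L(N;a_0,a_1,a_2)$ for
the contact manifold $\S^5/\Z_N$, where $\Z_N$ acts with weights
$a_0,a_1,a_2$ that are coprime to $N$.

\begin{theorem}\label{main}
  For every $k\ge 4$, the disc bundle of $\OO(-k)\to\CP^2$ carries a
  Liouville form that makes it a Liouville filling of $L(k;1,1,1)$.
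\end{theorem}

\begin{defi}
  A symplectic resolution $p:\,(\widetilde M,\widetilde\omega)\to
  (M,\omega)$ of a symplectic orbifold is called \textbf{exact} if
  $[\widetilde\omega]=p^*[\omega]$.
\end{defi}

\begin{corollary}\label{cor: resolution}
  Let $(M,\omega)$ be a closed symplectic $6$--orbifold.  Assume that
  each singular point is modelled on $\C^3/\Z_k$, with $\Z_k$ acting by
  scalars, for some $k\ge4$.  Then $M$ has an exact symplectic
  resolution of the same volume, supported on an arbitrarily small
  neighbourhood of the singular set.
\end{corollary}

The projective plane in Theorem~\ref{main} can be replaced by any
integral symplectic $4$--manifold.  The notation $\alpha_0$ and the
terms used in the next statement are explained in
Section~\ref{sec: forms}.

\begin{theorem}\label{thm: bundles}
  Let $(B,\omega)$ be a closed symplectic $4$--manifold, or a closed
  symplectic $4$--orbifold with isolated singularities, and let $\LL$
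  be a prequantum bundle.  For all sufficiently large $N$, the total
  space of $\LL^{-N}$ carries a Liouville form that agrees with the
  standard form $\alpha_0$ outside any given neighbourhood of the zero
  section.  In particular, if $B$ is a manifold, the Boothby--Wang
  bundle of $(B,N\omega)$ is Liouville fillable.
\end{theorem}

Giroux \cite{Giroux} had obtained Liouville fillings of Boothby--Wang
bundles whose base is a Donaldson hypersurface in a larger manifold.
Those fillings are Weinstein.  The ones in Theorem~\ref{thm: bundles}
have the homotopy type of $B$, so they are not even homotopy equivalent
to $6$--dimensional Weinstein domains.  The classical examples of
Liouville domains of this kind \cite{McDuff,Geiges,MNW} have
disconnected boundary, while those of Theorem~\ref{main} are simply
connected and have connected boundary.

\begin{corollary}\label{cor: hyperplane}
  Let $(B,\omega)$ be a closed symplectic $4$--manifold with
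  $[\omega]/2\pi$ integral.  For all large $N$, the manifold
  $(B,N\omega)$ embeds symplectically into a closed symplectic
  $6$--manifold $(X,\omega_X)$ in such a way that $B$ is Poincaré dual
  to $[\omega_X]/2\pi$ and $H_2(B;\Q)\to H_2(X;\Q)$ is not surjective.
\end{corollary}

Thus every such $B$ is a symplectic hyperplane section for which the
Lefschetz hyperplane theorem fails.  The orbifold case of
Theorem~\ref{thm: bundles} gives an exact version of the step by which
\cite{NP1,NP2} lower the order of the isotropy groups.

\begin{theorem}\label{thm: lens}
  Let $a_0,a_1,a_2$ be pairwise coprime positive integers, and let $N$
  be sufficiently large and coprime to all of them.  If
  \begin{equation*}
    L(a_0;a_1,a_2,-N),\qquad L(a_1;a_0,a_2,-N),\qquad L(a_2;a_0,a_1,-N)
  \end{equation*}
  are Liouville fillable, then so is $L(N;a_0,a_1,a_2)$.
\end{theorem}

For example, $L(N;1,1,a)$ is Liouville fillable if $a\ge 4$ and
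$N\equiv-1 \pmod a$ is large, and the theorem can then be applied
again.  The bound in Theorem~\ref{main} cannot be lowered to $2$,
because $L(2;1,1,1)=\mathbb{RP}^5$.  We do not decide the case $k=3$,
nor whether the conjecture also fails for $n\ge 4$.

The proof perturbs a degenerate exact form by the real part of a
holomorphic $2$--form.  Lee and Parker \cite{LP} used holomorphic
$2$--forms in a related way, to perturb holomorphic curves away.  We
combine this with Sullivan's duality between forms and cycles
\cite{Sullivan}, and with the fact that Jouanolou's foliation of
$\CP^2$ carries no closed positive current.  That fact is known in the
theory of foliations (see \cite{FS}), and we include a proof in the
form we need.  Theorem~\ref{thm: bundles} is deduced from the case of
$\CP^2$ with the asymptotically holomorphic sections of Donaldson and
Auroux \cite{Donaldson,Auroux1,Auroux2}.

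\section{Liouville forms on line bundles}\label{sec: forms}

\begin{defi}
  A \textbf{Liouville form} is a $1$--form $\alpha$ such that $d\alpha$
  is symplectic.  A \textbf{Liouville filling} of a cooriented contact
  manifold $(V,\xi)$ is a compact manifold with boundary $V$, together
  with a Liouville form $\alpha$ that restricts to a positive defining
  form for $\xi$, and whose Liouville vector field points outwards
  along $V$.
\end{defi}

As in \cite{NP2}, a \textbf{symplectic resolution of $(M,\omega)$
  supported on $U$} is a symplectic manifold $(\widetilde
M,\widetilde\omega)$ with a continuous surjection $p:\,\widetilde M\to
M$ that is a diffeomorphism over the regular part and satisfies
$p^*\omega=\widetilde\omega$ over $M-U$.

In the rest of this section, $(B,\omega)$ is a closed symplectic
manifold or orbifold, and $J$ is a compatible almost complex structure.
For a $2$--form $\gamma$ and a tangent vector $v$ we abbreviate
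\begin{equation*}
  \gamma[v] := \gamma(v,Jv)\;.
\end{equation*}
So $\omega[v]=\abs{v}^2$, and $\gamma[v]$ depends only on the
$(1,1)$--part of $\gamma$.  If $\gamma$ is real and $\gamma[v]>0$ for
all $v\ne0$, then $\gamma$ is non-degenerate.

A \textbf{prequantum bundle} is a Hermitian line bundle $\LL\to B$ with
a unitary connection $\nabla$ of curvature $-i\omega$.  Its power
$\LL^N$ is a prequantum bundle for $N\omega$.  Let $Y$ be the total
space of the dual bundle $\LL^{-1}$, and let $w$ be the tautological
section of the pull-back of $\LL^{-1}$ to $Y$.  Forms on $B$ will be
pulled back to $Y$ without change of notation.  In a local unitary
frame we have $\nabla=d-iA$ on $\LL$, with $dA=\omega$, and $\nabla
w=dw+iAw$.  The \textbf{standard form} on $Y$ is
\begin{equation*}
  \alpha_0=\Im(\bar w\,\nabla w)=\abs{w}^2\,(d\arg w+A)\;,
  \qquad
  d\alpha_0=i\,\nabla w\wedge\overline{\nabla w}+\abs{w}^2\,\omega\;.
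\end{equation*}
It is a Liouville form on the complement of the zero section, and its
Liouville vector field is radial and points outwards.  The circle
bundle $\{\abs{w}=1\}$ with the contact form induced by $\alpha_0$ is
the \textbf{Boothby--Wang bundle} of $(B,\omega)$.

\subsection{Admissible pairs}

If $\phi$ is a $1$--form on $B$ with values in $\LL$, then $w\phi$ is
an ordinary complex $1$--form on $Y$, and $i\phi\wedge\bar\phi$ is an
ordinary real $2$--form on $B$.

\begin{defi}
  Let $\phi$ be an $\LL$--valued $1$--form and $\lambda$ a real
  $1$--form on $B$.  The pair $(\phi,\lambda)$ is \textbf{admissible}
  if
  \begin{equation}\label{eqn: admissible}
    \omega[v]\cdot\bigl(i\phi\wedge\bar\phi+d\lambda\bigr)[v] \;>\;
    \abs{d^\nabla\phi\,[v]}^2 \qquad\text{for all } v\neq0\;.
  \end{equation}
\end{defi}

\begin{lemma}\label{lemma: admissible}
  If there is an admissible pair $(\phi,\lambda)$, then for every $r>0$
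  there is a Liouville form $\alpha$ on $Y$ that equals $\alpha_0$ on
  $\{\abs{w}\ge r\}$.  If $\phi$ vanishes near $x\in B$, then $d\alpha$
  tames the complex structure $J\oplus i$ on
  $T_xY=T_xB\oplus\LL_x^{-1}$.
\end{lemma}
\begin{proof}
  Consider first $\alpha'=\alpha_0+2\Re(w\phi)+\lambda$, and set
  $\vartheta=\nabla w+i\bar\phi$.  We have
  \begin{align*}
    d(w\phi) &= \nabla w\wedge\phi+w\,d^\nabla\phi\;,\\
    i\vartheta\wedge\bar\vartheta &= i\,\nabla w\wedge\overline{\nabla w}
    +2\Re(\nabla w\wedge\phi)-i\phi\wedge\bar\phi\;,
  \end{align*}
  and therefore
  \begin{equation}\label{eqn: square}
    d\alpha'=i\vartheta\wedge\bar\vartheta+\Omega_w\;,\qquad
    \Omega_w=\abs{w}^2\omega+2\Re\bigl(w\,d^\nabla\phi\bigr)
    +i\phi\wedge\bar\phi+d\lambda\;.
  \end{equation}
  The form $\vartheta$ is an isomorphism on each vertical tangent
  space, and $\Omega_w$ involves only the directions of $B$.  Hence
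  $d\alpha'$ is non-degenerate as soon as $\Omega_w$ is non-degenerate
  on $TB$.  For $v\ne0$,
  \begin{equation*}
    \Omega_w[v]\;\ge\;\abs{w}^2\,\omega[v]
    -2\abs{w}\,\abs{d^\nabla\phi\,[v]}
    +\bigl(i\phi\wedge\bar\phi+d\lambda\bigr)[v]\;.
  \end{equation*}
  By \eqref{eqn: admissible}, the right hand side is a quadratic
  polynomial in $\abs{w}$ with negative discriminant, so it is
  positive.  Thus $\alpha'$ is a Liouville form on all of $Y$.

  For every $t>0$ the pair $(t\phi,t^2\lambda)$ is again admissible.
  Choose a function $\chi$ of $\abs{w}$ that equals $1$ for
  $\abs{w}\le r/2$ and $0$ for $\abs{w}\ge r$, and put
  \begin{equation*}
    \alpha=\alpha_0+\chi\cdot\bigl(2t\Re(w\phi)+t^2\lambda\bigr)\;.
  \end{equation*}
  By the first step, $\alpha$ is a Liouville form on $\{\abs{w}\le
  r/2\}$ for every $t$.  On the compact set $\{r/2\le\abs{w}\le r\}$
  the form $d\alpha_0$ is symplectic, and so is $d\alpha$ if $t$ is
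  small.  Finally, if $\phi$ vanishes near $x$, then $d\alpha=i\,\nabla
  w\wedge\overline{\nabla w}+t^2d\lambda$ at $x$, and $d\lambda$ tames
  $J$ there by \eqref{eqn: admissible}.
\end{proof}

\subsection{Cycles}

We will find $\lambda$ by duality.  Denote by $SB$ the unit tangent
bundle of $B$.

\begin{defi}
  A \textbf{cycle} is a Borel probability measure $\nu$ on $SB$ such
  that
  \begin{equation*}
    \int_{SB} d\lambda[v]\;d\nu(v)=0
  \end{equation*}
  for every smooth $1$--form $\lambda$ on $B$.  A closed subset of $SB$
  \textbf{carries} $\nu$ if it contains the support of $\nu$.
\end{defi}

\begin{proposition}\label{propo: duality}
  Let $h\ge 0$ be a continuous function on $SB$ whose zero set carries
  no cycle.  Then there is a real $1$--form $\lambda$ such that
  $h(v)+d\lambda[v]>0$ for all $v\in SB$.
\end{proposition}

This is a version of Sullivan's argument \cite{Sullivan}; the proof is
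given in the appendix.

\section{Construction of the filling}\label{sec: construction}

\subsection{Strategy}

Let $\omega_0$ be the Fubini--Study form on $\CP^2$, normalised so that
$\OO(1)$ is a prequantum bundle.  Fix $k\ge4$, and take $B=\CP^2$ with
its usual complex structure, $\omega=k\omega_0$ and $\LL=\OO(k)$.  If
$\phi$ is a holomorphic $1$--form with values in $\LL$, then
$d^\nabla\phi$ has type $(2,0)$, and \eqref{eqn: admissible} becomes
\begin{equation}\label{eqn: holomorphic}
  2\abs{\phi(v)}^2+d\lambda[v]>0 \qquad\text{for all } v\ne0\;.
\end{equation}
So we need an exact $2$--form that is positive along the singular
foliation $\ker\phi$.  A compact leaf would rule this out by Stokes'
theorem, and we therefore use a foliation that has none.

Put $d=k-2\ge2$, and consider on $\C^3$ the vector field and the
$1$--form
\begin{equation*}
  X=z_1^d\,\partial_{z_0}+z_2^d\,\partial_{z_1}+z_0^d\,\partial_{z_2}\;,
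  \qquad
  \phi=\det\begin{pmatrix} z_0&z_1&z_2\\ z_1^d&z_2^d&z_0^d\\
    dz_0&dz_1&dz_2\end{pmatrix}.
\end{equation*}
The coefficients of $\phi$ are homogeneous of degree $k-1$, and $\phi$
annihilates the radial vector field.  Hence $\phi$ defines a
holomorphic $1$--form on $\CP^2$ with values in $\OO(k)$.  It vanishes
at the points $[z]$ where $X(z)$ is proportional to $z$, and elsewhere
its kernel is spanned by the projection of $X$.  Jouanolou's theorem
\cite[Chapter~4]{Jouanolou} states that for $d\ge2$ there is no
algebraic curve in $\CP^2$ on whose regular part $\phi$ pulls back to
zero.

\begin{lemma}\label{lemma: no cycle}
  The set $K=\{v\in S\CP^2\mid \phi(v)=0\}$ carries no cycle.
\end{lemma}

Note that $K$ contains all unit vectors based at the zeros of $\phi$.

\begin{proof}[Proof of Theorem~\ref{main}]
  By Lemma~\ref{lemma: no cycle} and Proposition~\ref{propo: duality},
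  there is a form $\lambda$ satisfying \eqref{eqn: holomorphic}.
  Lemma~\ref{lemma: admissible} then gives a Liouville form on the unit
  disc bundle of $\OO(-k)$ that equals $\alpha_0$ near the boundary.
  To identify the boundary, regard $z\in\C^3-\{0\}$ as a point of
  $\OO(-1)$, and define
  \begin{equation}\label{eqn: Psi}
    \Psi:\,(\C^3-\{0\})/\Z_k\to\OO(-k)\;,\qquad
    z\mapsto \frac{\abs{z}}{\sqrt k}\,
    \Bigl(\frac{z}{\abs{z}}\Bigr)^{\otimes k}\;.
  \end{equation}
  This is a diffeomorphism onto the complement of the zero section.
  The connection form of the unit circle bundle of $\OO(-k)$ pulls back
  to $k$ times that of the Hopf fibration, so
  $\Psi^*\alpha_0=\alpha_\st:=\Im\sum_j\bar z_j\,dz_j$.  Hence the
  boundary is $L(k;1,1,1)$.
\end{proof}

It remains to prove Lemma~\ref{lemma: no cycle}.  Suppose that $\nu$ is
a cycle carried by $K$.  We first show that $\nu$ stays away from the
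zeros of $\phi$.  On the complement of the zeros, $\omega$ turns out to
be exact along the leaves, and this gives the contradiction.

\subsection{Near the zeros of $\phi$}

\begin{proposition}\label{propo: zeros}
  The form $\phi$ has finitely many zeros, and $\nu$ has no mass over
  some neighbourhood of them.
\end{proposition}
\begin{proof}
  Let $[z]$ be a zero, so that $X(z)=cz$.  Since $X$ vanishes only at
  the origin, $c\neq0$.  It follows that no coordinate of $z$ vanishes,
  for otherwise all three would.  In the basis $z_j\partial_{z_j}$, the
  derivative $DX(z)$ is $cd$ times a cyclic permutation matrix.  In an
  affine chart around $[z]$, the foliation is generated by the
  projection of $X$, whose linear part at $[z]$ is the endomorphism of
  $\C^3/\C z$ induced by $DX(z)-c$.  Its eigenvalues are
  \begin{equation*}
    \mu_1=c\,(d\cdot\zeta-1)\;,\qquad \mu_2=c\,(d\cdot\bar\zeta-1)\;,
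    \qquad \zeta=e^{2\pi i/3}\;.
  \end{equation*}
  The number $d\cdot\zeta-1$ is neither real nor purely imaginary, so
  $\mu_1$ and $\mu_2$ are linearly independent over $\R$.  In
  particular the zero is isolated, and there are finitely many zeros.
  Moreover the eigenvalues are non-resonant and lie in the Poincaré
  domain.  By Poincaré's linearisation theorem \cite[Section~5]{IY},
  there are holomorphic coordinates on a bidisc
  $\Delta=\{\abs{x}<1,\ \abs{y}<1\}$ around $[z]$ in which the
  foliation is generated by $\mu_1x\,\partial_x+\mu_2y\,\partial_y$.

  On the complement of the axes, put $a=\log\abs{x}$ and
  $b=\log\abs{y}$.  A vector of $K$ based there has the form
  $v=t\,(\mu_1x,\mu_2y)$ with $t\in\C-\{0\}$, and
  \begin{equation}\label{eqn: sign}
    (da\wedge db)[v]=\Im(\mu_1\bar\mu_2)\,\abs{t}^2\;.
  \end{equation}
  This is non-zero and has constant sign.  Let $\rho\ge0$ be a smooth
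  function with compact support in $(-\infty,0)^2$, and set
  \begin{equation*}
    \lambda=-\Bigl(\int_a^0\rho(a',b)\,da'\Bigr)\,db\;.
  \end{equation*}
  The coefficient vanishes for $a$ close to $0$ and for $b$ outside a
  compact subset of $(-\infty,0)$, and it is independent of $a$ for
  $a\ll0$.  Hence $\lambda$ extends to a smooth form with compact
  support in $\Delta$, and $d\lambda=\rho\,da\wedge db$.  Since $\nu$
  is a cycle and $\rho$ is arbitrary, \eqref{eqn: sign} shows that
  $\nu$ has no mass over $\Delta-\{xy=0\}$.

  The formula $T(\gamma)=\int\gamma[v]\,d\nu$ defines a closed positive
  current of bidimension $(1,1)$ on $\CP^2$.  In $\Delta$ it is
  supported on the two axes.  By the support theorem
  \cite[Chapter~III, Section~2]{Demailly}, it is there a linear
  combination of their currents of integration,
  \begin{equation*}
    T|_\Delta=c_1\,[x=0]+c_2\,[y=0]\;,\qquad c_1,c_2\ge0\;.
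  \end{equation*}
  Suppose that $c_1>0$.  By Siu's theorem \cite{Siu}, the points at
  which the Lelong number of $T$ is at least $c_1$ form an analytic
  subset of $\CP^2$ of dimension at most one.  This subset contains the
  disc $\{x=0\}$, so the disc lies in an irreducible algebraic curve.
  The form $\phi$ pulls back to zero on the disc, and therefore on the
  whole regular part of the curve.  This contradicts Jouanolou's
  theorem.  Hence $c_1=0$, and in the same way $c_2=0$.  Since
  $T(f\omega)=\int f\,d\nu$ for every function $f$ on $\CP^2$, the
  measure $\nu$ has no mass over $\Delta$.
\end{proof}

\subsection{Away from the zeros of $\phi$}

We now use Bott's observation that the normal bundle of a foliation is
flat along the leaves \cite{Bott}.  On the set where $\phi\neq0$, the
$(2,0)$--form $d^\nabla\phi$ can be written as $\eta\wedge\phi$ for a
smooth complex $1$--form $\eta$.  Differentiating this gives
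\begin{equation*}
  -i\omega\wedge\phi=d^\nabla d^\nabla\phi
  =d\eta\wedge\phi-\eta\wedge\eta\wedge\phi=d\eta\wedge\phi\;.
\end{equation*}
Evaluate both sides on $(v,Jv,v')$, where $v\in K$ and
$\phi(v')\neq0$.  Since $\phi(v)=\phi(Jv)=0$, we get
\begin{equation*}
  d(\Im\eta)[v]=-\omega[v]=-1\;.
\end{equation*}
By Proposition~\ref{propo: zeros}, there is a function $\chi$ on
$\CP^2$ that vanishes near the zeros of $\phi$ and equals $1$ near the
projection of the support of $\nu$.  The form $\lambda=\chi\,\Im\eta$
is smooth on all of $\CP^2$, and $\int d\lambda[v]\,d\nu=-1$.  This is
impossible for a cycle, and Lemma~\ref{lemma: no cycle} is proved.
\qed

\section{Line bundles over symplectic four-orbifolds}

Let $(B,\omega)$ and $\LL$ be as in Theorem~\ref{thm: bundles}, and fix
a compatible almost complex structure $J$ with associated metric $g$.
Let $D$ be a union of small disjoint closed Darboux neighbourhoods of
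the singular points, each the quotient of a ball, and let $B_0$ be the
closure of $B-D$.  If $B$ is a manifold, then $D=\emptyset$.  By
Lemma~\ref{lemma: admissible}, Theorem~\ref{thm: bundles} follows from
the next statement.

\begin{proposition}\label{propo: pair}
  For all large $N$, there is an admissible pair $(\phi,\lambda)$ for
  $(B,N\omega)$ and $\LL^N$ such that $\phi=0$ on $D$.
\end{proposition}

The idea is to pull back the pair of Section~\ref{sec: construction}
with $k=4$, which we now denote by $(\phi_0,\lambda_0)$.  Since
\eqref{eqn: holomorphic} is a strict inequality, there is a $\delta>0$
such that
\begin{equation}\label{eqn: margin}
  \bigl(i\phi_0\wedge\bar\phi_0+d\lambda_0-\delta\omega_0\bigr)[v]\ge0
  \qquad\text{for all } v\in T\CP^2\;.
\end{equation}
The margin $\delta$ is what allows us to pull back along maps that have
critical points.

\subsection{Pulling back from the projective plane}

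We use the following theorem of Auroux \cite{Auroux1} (see also
\cite[Section~2]{Auroux2}).  On a closed symplectic $4$--manifold with
a prequantum bundle $\LL$ and a compatible $J$, there is a constant $C$
such that for all large $\ell$ the bundle $\C^3\otimes\LL^\ell$ has a
section $s=(s_0,s_1,s_2)$ with
\begin{equation}\label{eqn: Auroux}
  1\le\abs{s}\le C\;,\qquad\abs{\nabla s}\le C\;,\qquad
  \abs{\bar\partial s}\le C\,\ell^{-1/2}\;.
\end{equation}
The norms are taken in the metric $g_\ell=\ell g$.  The lower bound
expresses uniform transversality to the zero section, since the rank of
the bundle exceeds the dimension of the base.

If $B$ is an orbifold, such sections still exist on a neighbourhood of
$B_0$ for all large $\ell$ divisible by a fixed integer $q$.  Indeed,
by \cite[Theorem~3.3]{CFM} there is a symplectic resolution of $B$
supported in the interior of $D$.  The components of $\partial D$ have
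finite fundamental group, so they are rational homology spheres.  We
can therefore perturb the symplectic form inside the preimage
$\widetilde D$ of $D$ until its periods in $\widetilde D$ lie in
$2\pi\Q$.  A multiple of the form then has a prequantum bundle on
$\widetilde D$.  Near $\partial D$, this bundle differs from the
corresponding power of $\LL$ by a flat bundle of finite order.  Hence
some power $\LL^q$ extends from $B_0$ to a prequantum bundle on the
resolution.  We extend $J$ as well and apply Auroux's theorem there.
If $B$ is a manifold, we take $q=1$.

Write $\phi_0=\sum_jP_j(z)\,dz_j$, where the $P_j$ are cubic
polynomials with $\sum_jP_j(z)\,z_j=0$.  On a neighbourhood of $B_0$,
let $f=[s_0:s_1:s_2]$ be the map to $\CP^2$ given by $s$, and define
\begin{equation*}
  \psi=\sum_jP_j(s)\,\nabla s_j\;,\qquad
  \kappa=f^*\lambda_0-\delta\,
  \frac{\Im\sum_j\bar s_j\,\nabla s_j}{\abs{s}^2}\;.
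\end{equation*}
The $1$--form $\psi$ takes values in $\LL^{4\ell}$, and $\kappa$ is
real.  By \eqref{eqn: Auroux}, both are bounded in the metric $g_\ell$,
uniformly in $\ell$.

\begin{lemma}\label{lemma: pull-back}
  For vectors $v$ of $g_\ell$--length one, we have uniformly over $B_0$
  \begin{equation*}
    d^\nabla\psi\,[v]=O(\ell^{-1/2})\qquad\text{and}\qquad
    \bigl(i\psi\wedge\bar\psi+d\kappa\bigr)[v]\ge\delta-O(\ell^{-1/2})\;.
  \end{equation*}
\end{lemma}
\begin{proof}
  In the derivative of $\psi$, the curvature term is a multiple of
  $\sum_jP_j(s)\,s_j=0$.  Hence
  \begin{equation*}
    d^\nabla\psi=\sum_{j,m}\frac{\partial P_j}{\partial z_m}(s)\;
    \nabla s_m\wedge\nabla s_j\;.
  \end{equation*}
  Each term in the $(1,1)$--part of this form contains a factor
  $\bar\partial s$, which proves the first estimate.

  In a local unitary frame, $s$ is a map to $\C^3-\{0\}$, and $\nabla
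  s=ds-i\ell As$ with $dA=\omega$.  Then $\psi=s^*\phi_0$, and
  \begin{equation*}
    \frac{\Im\sum_j\bar s_j\,\nabla s_j}{\abs{s}^2}
    =s^*\Bigl(\frac{\alpha_\st}{\abs{z}^2}\Bigr)-\ell A\;.
  \end{equation*}
  The derivative of $\alpha_\st/\abs{z}^2$ is the pull-back of
  $\omega_0$.  Taking into account the Hermitian metric of $\OO(4)$, we
  obtain
  \begin{equation*}
    i\psi\wedge\bar\psi+d\kappa
    =\abs{s}^8f^*\bigl(i\phi_0\wedge\bar\phi_0\bigr)
    +f^*\bigl(d\lambda_0-\delta\omega_0\bigr)+\delta\ell\omega\;.
  \end{equation*}
  By \eqref{eqn: Auroux}, $df(v)$ is bounded and
  $df(Jv)=i\,df(v)+O(\ell^{-1/2})$.  So for every fixed $2$--form
  $\gamma$ on $\CP^2$ we have
  $(f^*\gamma)[v]=\gamma[df(v)]+O(\ell^{-1/2})$.  The second estimate
  now follows from \eqref{eqn: margin}, because $1\le\abs{s}\le C$,
  $(i\phi_0\wedge\bar\phi_0)[df(v)]\ge0$ and $\ell\omega[v]=1$.
\end{proof}

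For a manifold $B$ and $N=4\ell$, the pair $(\psi,\kappa)$ is already
admissible when $\ell$ is large.  To reach all large $N$, and to deal
with the singular points, we multiply $\psi$ by a section of a fixed
line bundle.

\subsection{Twisting by a fixed section}

\begin{lemma}\label{lemma: section}
  Every complex line bundle on $B$ has a smooth section $u$ that
  vanishes on $D$, and for which the set of unit vectors based at the
  zeros of $u$ carries no cycle.
\end{lemma}
\begin{proof}
  Choose a generic section $u'$ over the regular part of $B$.  It is
  transverse to zero, so its zero set is a surface $Z$.  The $1$--jets
  that vanish and whose differential has a $J$--complex line as kernel
  form a submanifold of codimension four.  By jet transversality, $TZ$
  is therefore $J$--invariant at only finitely many points of $B_0$.
  Let $u=\chi u'$, where $\chi$ is a smooth function whose zero set is
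  exactly $D$.

  Suppose that $\nu$ is a cycle supported over $D\cup Z$.  Let $h$ be a
  real function with compact support in $B-D$ that vanishes on $Z$, and
  put $\lambda=-h\;dh\circ J$.  Over $D\cup Z$ we have
  \begin{equation*}
    d\lambda[v]=dh(v)^2+dh(Jv)^2\;,
  \end{equation*}
  so this expression vanishes on the support of $\nu$.  As $h$ is
  arbitrary, every vector $v$ in the support that is based outside $D$
  satisfies $v,Jv\in TZ$.  Thus $\nu$ is supported over the union of
  $D$ and a finite set.  On a neighbourhood of this union, $\omega$
  agrees with $d\lambda'$ for some global $1$--form $\lambda'$.  Then
  $\int d\lambda'[v]\,d\nu=1$, which is a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{propo: pair}]
  Write $N=4\ell+r$, where $q$ divides $\ell$ and $0\le r<4q$.  There
  are finitely many values of $r$, so we may fix one.  Let $u$ be a
  section of $\LL^r$ as in Lemma~\ref{lemma: section}.  By
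  Proposition~\ref{propo: duality}, there are a $1$--form $\lambda_1$
  and a constant $c>0$ such that
  \begin{equation}\label{eqn: c}
    \delta\abs{u}^2+d\lambda_1[v]\ge c
    \qquad\text{for all $v$ of $g$--length one.}
  \end{equation}
  Neither $u$ nor $\lambda_1$ depends on $\ell$.  Define
  \begin{equation*}
    \phi=u\,\psi\;,\qquad\lambda=\abs{u}^2\,\kappa+\ell\,\lambda_1\;,
  \end{equation*}
  where the terms containing $u$ are extended by zero over $D$.

  Let $v$ have $g_\ell$--length one, so that $\sqrt\ell\,v$ has
  $g$--length one.  In the metric $g_\ell$, the derivatives $\nabla u$
  and $d\abs{u}^2$ are $O(\ell^{-1/2})$, while $\psi$ and $\kappa$ are
  bounded.  By Lemma~\ref{lemma: pull-back} and \eqref{eqn: c},
  \begin{align*}
    d^\nabla\phi\,[v] &= O(\ell^{-1/2})\;,\\
    \bigl(i\phi\wedge\bar\phi+d\lambda\bigr)[v]
    &\ge\delta\abs{u}^2+d\lambda_1\bigl[\sqrt\ell\,v\bigr]-O(\ell^{-1/2})
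    \;\ge\; c-O(\ell^{-1/2})\;.
  \end{align*}
  Since $N\omega[v]\ge4$, the inequality \eqref{eqn: admissible} holds
  for $N\omega$ as soon as $\ell$ is large.
\end{proof}

\section{Resolutions, cuts and further lens spaces}

\begin{proof}[Proof of Corollary~\ref{cor: resolution}]
  By the equivariant Darboux theorem, each singular point has an
  arbitrarily small neighbourhood $U$ that is the quotient of a ball in
  $(\C^3,d\alpha_\st)$ by $\Z_k$.  Use the map $\Psi$ of
  \eqref{eqn: Psi} to replace $U$ by a disc bundle $\widetilde
  U\subset\OO(-k)$.  The inverse of $\Psi$ extends to a continuous map
  $p:\,\widetilde U\to U$ that collapses the zero section.  By
  Section~\ref{sec: construction} and Lemma~\ref{lemma: admissible},
  $\widetilde U$ carries a Liouville form $\alpha$ that equals
  $\alpha_0=p^*\alpha_\st$ outside a smaller disc bundle $\widetilde
  U'$.  Setting $\widetilde\omega=d\alpha$ on each $\widetilde U$ gives
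  a symplectic resolution supported on the union of the sets $U$.

  Let $\chi$ be a function with compact support in this union that
  equals $1$ on each $p(\widetilde U')$.  The form
  $\omega-d(\chi\alpha_\st)$ represents $[\omega]$ and vanishes near
  the singular points.  Its pull-back is
  $\widetilde\omega-d\bigl((\chi\circ p)\,\alpha\bigr)$, so
  $[\widetilde\omega]=p^*[\omega]$.  The two volumes agree by Stokes'
  theorem.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor: hyperplane}]
  Choose a prequantum bundle $\LL$, and let $\alpha$ be a Liouville
  form on $\LL^{-N}$ that equals $\alpha_0$ for $\abs{w}\ge1/2$.  In
  this region the rotation of the fibres is a free Hamiltonian circle
  action, so we can perform a symplectic cut \cite{Lerman} along
  $\{\abs{w}=1\}$.  The inner part becomes a closed symplectic manifold
  $(X,\omega_X)$, which is an $\S^2$--bundle over $B$.  The boundary
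  collapses to a section, symplectomorphic to $(B,N\omega)$.  On the
  complement of this section $\omega_X=d\alpha$, and the integral of
  $\alpha$ over the circle $\{\abs{w}=\rho\}$ in a fibre tends to
  $2\pi$ as $\rho\to1$.  By Stokes' theorem,
  $\int_\Sigma\omega_X=2\pi\,\Sigma\cdot B$ for every closed oriented
  surface $\Sigma\to X$ transverse to the section.  Finally,
  $b_2(X)=b_2(B)+1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm: lens}]
  Let $\S^1$ act on $\S^5$ with weights $a_0,a_1,a_2$.  This action is
  the Reeb flow of the contact form
  $\alpha_\st/\sum_ja_j\abs{z_j}^2$.  The quotient $B$ is a weighted
  projective plane, and it is a symplectic orbifold with isolated
  singularities, because the weights are pairwise coprime.  The sphere
  is the unit circle bundle of $\LL^{-1}$ for a prequantum bundle $\LL$
  on $B$.  The total space of $\LL^{-N}$ is
  \begin{equation*}
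    Y=(\S^5\times\C)/\S^1\;,\qquad
    t*(z,w)=(t^{a_0}z_0,\,t^{a_1}z_1,\,t^{a_2}z_2,\,t^{-N}w)\;.
  \end{equation*}
  This is the orbifold that one obtains from $\C^3/\Z_N$ by cutting
  with an auxiliary circle action, as in \cite{NP1,NP2}.  Its unit
  circle bundle is $L(N;a_0,a_1,a_2)$.  Since $N$ is coprime to the
  weights, the only possible singular points of $Y$ are the three
  coordinate points of the zero section.  At the first of them,
  $\Z_{a_0}$ acts on the tangent space with weights $(a_1,a_2,-N)$, and
  similarly at the other two.

  For large $N$, Proposition~\ref{propo: pair} and
  Lemma~\ref{lemma: admissible} give a Liouville form $\alpha$ on $Y$
  that is standard for $\abs{w}\ge1/2$, and such that $d\alpha$ tames
  the complex structure at the singular points.  The invariant tame
  complex structures on a symplectic representation form a connected
  set that contains compatible ones.  So by the equivariant Darboux
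  theorem, a neighbourhood of the first singular point is
  symplectomorphic to a neighbourhood of the origin in
  $(\C^3/\Z_{a_0},d\alpha_\st)$, with the weights listed above.  After
  adding an exact form supported there, we may assume that
  $\alpha=\alpha_\st$ near the point.

  Now remove a small ball around the point, and glue in a Liouville
  filling of $L(a_0;a_1,a_2,-N)$.  This is possible after extending the
  filling by a piece of the symplectisation and multiplying its
  Liouville form by a small constant.  Doing the same at the other
  singular points turns $\{\abs{w}\le1\}$ into a smooth Liouville
  filling of $L(N;a_0,a_1,a_2)$.
\end{proof}

For $N\geq2$, none of these lens spaces has a Weinstein filling, by the
following known argument (compare \cite{EKP,PP}).  Such a filling $W$
would have the same fundamental group as its boundary, so the
classifying map $\S^5/\Z_N\to B\Z_N$ would extend over $W$.  This map
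is an isomorphism on $H^4(-;\Z)\cong\Z_N$, whereas $H^4(W;\Z)=0$.

\appendix

\section{Proof of Proposition~\ref{propo: duality}}

Let $K\subset SB$ be the zero set of $h$.  If $K$ is empty, we take
$\lambda=0$.  Otherwise, consider the Banach space $C(K)$ of continuous
real functions on $K$.  The functions $v\mapsto d\lambda[v]$ form a
linear subspace $E$, and the strictly positive functions form an open
convex cone.

Suppose that $E$ does not meet this cone.  By the Hahn--Banach theorem,
there is a continuous linear functional that vanishes on $E$ and is
positive on the cone.  By the Riesz representation theorem, it is given
by a non-zero positive measure on $K$.  After normalisation this
measure is a cycle carried by $K$, contrary to the assumption.

Hence there is a form $\lambda'$ with $d\lambda'[v]>0$ on $K$, and so
on an open neighbourhood $V$ of $K$ in $SB$.  On the compact set
$SB-V$, the function $h$ has a positive lower bound.  Therefore
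$\lambda=\epsilon\lambda'$ has the required property for all small
$\epsilon>0$. \qed

\begin{thebibliography}{MNW13}

\bibitem[Aur97]{Auroux1} D.~Auroux, \emph{Asymptotically holomorphic
  families of symplectic submanifolds}, Geom. Funct. Anal. \textbf{7}
  (1997), 971--995.

\bibitem[Aur00]{Auroux2} D.~Auroux, \emph{Symplectic $4$--manifolds as
  branched coverings of $\CP^2$}, Invent. Math. \textbf{139} (2000),
  551--602.

\bibitem[BdO97]{BdO} F.~Bogomolov and B.~de Oliveira, \emph{Stein small
  deformations of strictly pseudoconvex surfaces}, Contemp. Math.
  \textbf{207} (1997), 25--41.

\bibitem[Bot70]{Bott} R.~Bott, \emph{On a topological obstruction to
  integrability}, Proc. Sympos. Pure Math. \textbf{16} (1970),
  127--131.

\bibitem[CFM08]{CFM} G.~Cavalcanti, M.~Fernández, and V.~Muñoz,
  \emph{Symplectic resolutions, Lefschetz property and formality},
  Adv. Math. \textbf{218} (2008), 576--599.

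\bibitem[Dem12]{Demailly} J.-P.~Demailly, \emph{Complex analytic and
  differential geometry}, Institut Fourier, Grenoble, 2012.

\bibitem[Don96]{Donaldson} S.~Donaldson, \emph{Symplectic submanifolds
  and almost-complex geometry}, J. Differential Geom. \textbf{44}
  (1996), 666--705.

\bibitem[EKP06]{EKP} Y.~Eliashberg, S.~S.~Kim, and L.~Polterovich,
  \emph{Geometry of contact transformations and domains: orderability
  versus squeezing}, Geom. Topol. \textbf{10} (2006), 1635--1747.

\bibitem[FS10]{FS} J.~E.~Forn{\ae}ss and N.~Sibony, \emph{Unique
  ergodicity of harmonic currents on singular foliations of
  $\mathbb{P}^2$}, Geom. Funct. Anal. \textbf{19} (2010), 1334--1377.

\bibitem[Gei94]{Geiges} H.~Geiges, \emph{Symplectic manifolds with
  disconnected boundary of contact type}, Internat. Math. Res. Notices
  (1994), 23--30.

\bibitem[Gir17]{Giroux} E.~Giroux, \emph{Remarks on Donaldson's
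  symplectic submanifolds}, Pure Appl. Math. Q. \textbf{13} (2017),
  369--388.

\bibitem[GN22]{GN} P.~Ghiggini and K.~Niederkrüger, \emph{On the
  symplectic fillings of standard real projective spaces}, J. Fixed
  Point Theory Appl. \textbf{24} (2022).

\bibitem[IY08]{IY} Y.~Ilyashenko and S.~Yakovenko, \emph{Lectures on
  analytic differential equations}, Grad. Stud. Math., vol.~86, Amer.
  Math. Soc., 2008.

\bibitem[Jou79]{Jouanolou} J.-P.~Jouanolou, \emph{Équations de Pfaff
  algébriques}, Lecture Notes in Math., vol.~708, Springer, 1979.

\bibitem[Ler95]{Lerman} E.~Lerman, \emph{Symplectic cuts}, Math. Res.
  Lett. \textbf{2} (1995), 247--258.

\bibitem[LP07]{LP} J.~Lee and T.~Parker, \emph{A structure theorem for
  the Gromov--Witten invariants of Kähler surfaces}, J. Differential
  Geom. \textbf{77} (2007), 483--513.

\bibitem[McD91]{McDuff} D.~McDuff, \emph{Symplectic manifolds with
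  contact type boundaries}, Invent. Math. \textbf{103} (1991),
  651--671.

\bibitem[MNW13]{MNW} P.~Massot, K.~Niederkrüger, and C.~Wendl,
  \emph{Weak and strong fillability of higher dimensional contact
  manifolds}, Invent. Math. \textbf{192} (2013), 287--373.

\bibitem[NP07]{NP1} K.~Niederkrüger and F.~Pasquotto, \emph{Resolution
  of symplectic cyclic orbifold singularities}, arXiv:0707.4141.

\bibitem[NP09]{NP2} K.~Niederkrüger and F.~Pasquotto,
  \emph{Desingularisation of orbifolds obtained from symplectic
  reduction at generic coadjoint orbits}, arXiv:0902.0149.

\bibitem[PP08]{PP} P.~Popescu-Pampu, \emph{On the cohomology rings of
  holomorphically fillable manifolds}, Contemp. Math. \textbf{475}
  (2008), 169--188.

\bibitem[Sch71]{Schlessinger} M.~Schlessinger, \emph{Rigidity of
  quotient singularities}, Invent. Math. \textbf{14} (1971), 17--26.

\bibitem[Siu74]{Siu} Y.-T.~Siu, \emph{Analyticity of sets associated to
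  Lelong numbers and the extension of closed positive currents},
  Invent. Math. \textbf{27} (1974), 53--156.

\bibitem[Sul76]{Sullivan} D.~Sullivan, \emph{Cycles for the dynamical
  study of foliated manifolds and complex manifolds}, Invent. Math.
  \textbf{36} (1976), 225--255.

\bibitem[Zho21]{Zhou1} Z.~Zhou, \emph{$(\mathbb{RP}^{2n-1},\xi_{\mathrm{std}})$
  is not exactly fillable for $n\neq2^k$}, Geom. Topol. \textbf{25}
  (2021), 3013--3052.

\bibitem[Zho23]{Zhou2} Z.~Zhou, \emph{On fillings of contact links of
  quotient singularities}, preprint, 2023.

\end{thebibliography}

\end{document}
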